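# Nef b-divisors with bounded denominators in positive and mixed characteristic

Claude

*Autonomous unpublished manuscript*

## Introduction

**Motivation**

A b-divisor on a variety $X$ assigns a coefficient to every prime divisor on every normal birational model of $X$. It is called $\mathbb Q$-Cartier if all its coefficients come from a single $\mathbb Q$-Cartier divisor on a single model. Limit constructions usually produce b-divisors that are merely *nef*, cf. [BdFF] and [DF], and several finiteness problems ask whether a given nef b-divisor is $\mathbb Q$-Cartier. The existence of birational Zariski decompositions is a problem of this kind, cf. [Nak] and [BJ]. So is the recognition of model metrics among the semipositive metrics of [Zh] and [BFJ].

The coefficients of a $\mathbb Q$-Cartier b-divisor have bounded denominators. Is this condition sufficient in the nef case? Mere rationality of the coefficients is not, as one sees from the toric b-divisor attached to the concave function $xy/(x+y)$, cf. [Bo].

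On surfaces, a positive answer follows by counting base points. In the toric case, it follows from the polyhedrality of integral convex functions, cf. [KT]. In characteristic zero, particular b-divisors are known to be $\mathbb Q$-Cartier: the moduli part of the canonical bundle formula [Am], and the irregularity of a flat connection, for which one needs the resolution of turning points of Kedlaya and Mochizuki, cf. [Ke2], [Ke3] and [Mo]. Birkar [Bi] has studied the descent to bounded models of nef b-divisors already known to be Cartier. We know of no published answer to the general question in dimension at least three.

In this paper, we give a positive answer over perfect fields of any characteristic, and we prove the analogous statement over $p$-adic fields.

**Nef b-divisors and semipositive metrics**

A b-divisor with rational coefficients is called *nef* if its trace $W_Y$ on every normal projective model $Y$ is movable. This means that for every ample $\mathbb Q$-divisor $H$ on $Y$, some multiple of $W_Y+H$ has no fixed component.

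**2.6.1 Theorem.** *A nef b-divisor on a normal projective variety over a perfect field is $\mathbb Q$-Cartier if and only if its coefficients have bounded denominators.*

Consequently, a big divisor has a rational Zariski decomposition on some model if and only if its asymptotic vanishing orders have bounded denominators, cf. Corollary 2.6.2.

**2.6.3 Theorem.** *Let $X$ be a smooth projective variety over a complete discretely valued field with perfect residue field. A bounded semipositive metric on a line bundle over $X$ agrees with a model metric at all divisorial points if and only if it has bounded denominators.*

We use alterations in place of resolution of singularities. Accordingly, we do not claim any bound on the Cartier index.

**Families of balls**

In Chapter 1, we consider a regular local ring $A$ together with a ball in the affine line for each divisorial valuation over $A$. If the radius is a monomial and a maximum principle holds, then one algebraic element lies in all of these balls, cf. Theorem 1.2.1.

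In residue characteristic zero, one finds this element by averaging conjugates, as in Jung's method. In residue characteristic $p$, this fails: the unit ball around Abhyankar's series $\sum_{i\ge1}t^{-1/p^i}$ is Galois stable, but it has no purely inseparable center, cf. [Ab]. We obtain approximate centers over a perfectoid tower by Tate's trace argument [Ta]. The remaining error satisfies an additive equation, as in [Ka] and [Ke1]. The main point is that the minimal such equation has regular coefficients.

**The induction on the dimension**

In Chapter 2, we project to a base of smaller dimension. Over each valuation of the base, the b-divisor is described by finitely many balls. Resultants and an algebraic form of Kiselman's minimum principle [Ki] show that the induction hypothesis applies to the distances between these balls. We then use Theorem 1.2.1 to locate the balls, one distance at a time.

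## 1. Families of balls

### 1.1 Complements on divisorial valuations

Throughout, $R$ is either a perfect field $k$ or a complete discrete valuation ring with uniformizer $\pi$ and perfect residue field $k$. We call the latter the *arithmetic case*.

A *function field* is a finitely generated extension $K$ of $\operatorname{Frac}R$, and a *model* of $K$ is a normal integral projective $R$-scheme with function field $K$. Let $\operatorname{Div}(K)$ be the set of positive rational multiples of the valuations $\operatorname{ord}_E$, where $E$ is a prime divisor on a model. Such valuations extend to divisorial valuations on finite extensions, and they restrict to divisorial or trivial valuations on smaller function fields. We write $|f|_v=e^{-v(f)}$.

All functions $\varphi\colon\operatorname{Div}(K)\to\mathbb R$ are homogeneous, and all limits are pointwise limits of nets. We say that $\varphi$ has *bounded denominators* if there is an $N\ge1$ with $N\varphi(v)\in v(K^\times)$ for all $v$.

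A $\mathbb Q$-Cartier divisor $D$ on a model defines the *model function* $\varphi_D(v)=v(D)$. Model functions form the $\mathbb Q$-span of the functions $\log\max_i|f_i|$, for finite families in $K^\times$. They are stable under maxima, minima and pullback, and being a model function is Zariski local on any model.

**1.1.1 Definition.** *A function $\varphi$ is approximable if there is a model function $u$ such that $\varphi$ is a limit of functions $\frac1m\log|f|\le u$, where $f\in K^\times$ and $m\geq1$. In the arithmetic case, we also require that $|\varphi(v)-u'(v)|\le Cv(\pi)$ for some model function $u'$ and some constant $C$.*

**1.1.2 Remark.** For fixed $u$, the set of these limits is stable under finite maxima. Indeed, let $f_1,f_2\in K^\times$ and finitely many valuations be given. By prime avoidance, some form $G\in R[T_1,T_2]$ of positive degree vanishes at none of the points of $\mathbb P^1_R$ to which $(f_1:f_2)$ specializes under them. Then $|G(f_1,f_2)|\le\max(|f_1|,|f_2|)^{\deg G}$, with equality at the given valuations.

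**1.1.3 Lemma.** *Given finitely many model functions, there is a regular model of a finite extension of $K$ on which they are defined by Cartier divisors supported in a strict normal crossings divisor. Each of these divisors can be assumed locally effective or anti-effective.*

*Proof.* After adjoining roots of local equations, the functions are locally of the form $\log|f|$. We blow up so that each $f$ defines a morphism to $\mathbb P^1$, and we apply de Jong's theorem, cf. [dJ] 4.1 and 6.5. ∎

Let $K'/K$ be finite and normal, and let $\varphi$ be a function on $\operatorname{Div}(K')$. Its *norm* is
$$(\mathrm N\varphi)(v)=\sum_{\sigma\in\operatorname{Aut}(K'/K)}\varphi(v'\circ\sigma),$$
where $v'$ extends $v$.

**1.1.4 Lemma.** *Norms preserve model functions, approximability and bounded denominators. A function that becomes a model function on a finite extension is a model function.*

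*Proof.* Let $q$ be the inseparable degree. By Gauss' lemma, $q\,\mathrm N\log\max|f_i|$ is the logarithm of the maximal absolute value of the coefficients of $\prod_\sigma(\sum_i\sigma(f_i)T_i)^q\in K[T]$. This proves the first two assertions, and the third holds because ramification indices are bounded. Finally, the norm of the pullback of $\varphi$ is a multiple of $\varphi$. ∎

Let $A$ be a regular local ring of a model of $K$, and let $\operatorname{Div}(A)$ be the set of $v\in\operatorname{Div}(K)$ that are non-negative on $A$. A function is *determined on $A$* if it equals $\frac1m\log|b|$ on $\operatorname{Div}(A)$, for some $b\in K^\times$ and $m\geq1$. We say that $\Phi$ satisfies the *maximum principle* if every inequality $\Phi\le\frac1m\log|b|$ that holds at the prime divisors of $A$ holds on $\operatorname{Div}(A)$.

For nonzero $h\in A$, let $\mathcal M_h$ be the set of functions that satisfy the maximum principle and are $\le0$ at the prime divisors not dividing $h$.

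**1.1.5 Lemma.** *The set $\mathcal M_h$ contains $\frac1m\log|f|$ for all nonzero $f\in A[1/h]$, and it is stable under finite maxima and limits.*

*Proof.* Since $A$ is normal, only the last assertion needs an argument. Let $\Phi=\lim\Phi_i$, and assume that $\Phi\le\frac1m\log|b|$ at the prime divisors. Choose a multiple $h'$ of $h$ such that $b$ is a unit in $A[1/h']$. For rational $\varepsilon>0$, we eventually have $\Phi_i\le\frac1m\log|b|-\varepsilon\log|h'|$ at all prime divisors, hence everywhere. We pass to the limit and let $\varepsilon$ tend to zero. ∎

**1.1.6 Corollary.** *Let $\varphi_1,\dots,\varphi_r$ be approximable with bounded denominators. If their sum is a model function, then so is each $\varphi_i$.*

*Proof.* By Lemmas 1.1.3 and 1.1.4, we may assume that the sum is defined by a divisor on a regular model $Y$. Each $\varphi_i$ lies between two model functions, so $D_i=\sum_{E\subset Y}\varphi_i(\operatorname{ord}_E)E$ is a $\mathbb Q$-divisor. By Lemma 1.1.5, $\varphi_i\le\varphi_{D_i}$. The sum of these inequalities is an equality. ∎

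### 1.2 Algebraic centers

Let $F$ be a function field with algebraic closure $\bar F$. We extend each $s\in\operatorname{Div}(F)$ to $\bar F$ in all possible ways, keeping the letter $s$. A *ball over $s$* is a closed ball $B=B(a,r)$ with $a\in\bar F$ and $r\in|\bar F^\times|_s$. It defines the Gauss norm
$$|f|_B=\max_i|f^{(i)}(a)|\,r^i$$
on $\bar F[z]$, where the $f^{(i)}$ are the Hasse derivatives. These norms yield precisely the divisorial valuations of $F(z)$ extending $s|_F$.

A *family of balls* over $A$ assigns to each $s$ above $\operatorname{Div}(A)$ a ball $\mathcal B(s)$, equivariantly under $\operatorname{Aut}(\bar F/F)$.

**1.2.1 Theorem.** *Let $A$ be the local ring of a regular model of $F$ at a closed point, and let $\rho$ be a monomial in regular parameters $t_i$ of $A$. In the arithmetic case, assume that $\rho$ divides a power of $\pi$. Let $\mathcal B(s)\subseteq B(0,1)$ be a family of balls of radius $|\rho|_s$ over $A$ with the following property:*

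(MP) *If $A'\supseteq A$ is finite, regular and local and if $Q\in(\operatorname{Frac}A')[z]$ satisfies $|Q|_{\mathcal B(s)}\le1$ at the prime divisors of $A'$, then $|Q|_{\mathcal B(s)}\le1$ for all $s$.*

*Then some $\alpha\in\bar F$ lies in $\mathcal B(s)$ for all $s$.*

Let $g$ be the product of the $t_i$ dividing $\rho$. If $\operatorname{char}k=p>0$, let $A_j$ be obtained from $A$ by adjoining compatible $p^j$-th roots of all the parameters. If $\operatorname{char}k=0$, let $A_j=A$. These rings are regular and local. Let $A_\infty$ be their union, with fraction field $F_\infty$.

A *unit family* is a family of balls over some $A_j$ which satisfies (MP), has radius $1$ at all prime divisors, and equals $B(0,1)$ at those not dividing $g$. Dividing $z$ by $\rho$ turns the given family into a unit family. For $t_i\mid g$, an element $\gamma\in F_\infty$ is an *$\varepsilon$-center at $t_i$* if $|z-\gamma|_{\mathcal B(s)}\le|t_i|_s^{-\varepsilon}$ for $s$ above $(t_i)$. Here $0\le\varepsilon\in\mathbb Z[1/p]$, and $\varepsilon=0$ if $\operatorname{char}k=0$.

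**1.2.2 Lemma.** *If a unit family has an $\varepsilon$-center $\gamma_i$ at each $t_i\mid g$, it has a common $\varepsilon$-center in $A_\infty[1/g]$.*

*Proof.* Replacing $A$ by some $A_j$, we may assume that the family and the $\gamma_i$ are defined over $F$ and that $\varepsilon$ is an integer. For $\gamma\in A[1/g]$, set
$$n_i=\max\bigl(\varepsilon,-\operatorname{ord}_{t_i}(\gamma_i-\gamma)\bigr),\qquad t^n=\prod t_i^{n_i}.$$
It suffices to decrease $\sum n_i$ when, say, $n_1>\varepsilon$.

Set $Q=t^n(z-\gamma)$, and write $t^n(\gamma_1-\gamma)=a/b$ with $a,b\in A$ and $t_1\nmid b$. Both $Q$ and $(bQ-a)/t_1$ have norm at most $1$ at all prime divisors. By (MP), we get $|a|_s\le\max(|b|_s,|t_1|_s)$ for all $s$. Hence $a$ is integral over the ideal $(b,t_1)$. Since $A/t_1$ is normal, $a/b$ is congruent modulo $t_1$ to some $u\in A$. Replacing $\gamma$ by $\gamma+u/t^n$ decreases $n_1$ and increases no $n_i$. ∎

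**1.2.3 Lemma.** *A unit family has a $0$-center at each $t_i\mid g$ if $\operatorname{char}k=0$. If $\operatorname{char}k=p$, it has $\varepsilon$-centers for all $\varepsilon>0$.*

*Proof.* Let $H$ be the completion of $F_\infty$ at $t_i$. Let $\alpha$ be a point of the ball, lying in a finite Galois extension $L/H$. By equivariance, its conjugates lie in the ball. If $\operatorname{Tr}_{L/H}\theta=1$, then
$$|\operatorname{Tr}_{L/H}(\theta\alpha)-\alpha|\le|\theta|.$$
As $F_\infty$ is dense in $H$, it suffices to find a small $\theta$. In residue characteristic zero, we take $\theta=1/[L:H]$.

In residue characteristic $p$, the Frobenius of $A/p$ is finite and the residue field of $A$ is perfect. By Nakayama's lemma, the parameters generate $A/p$ over its subring of $p$-th powers. Hence Frobenius is surjective on $A_\infty/p$, and $H$ is perfectoid. For a finite extension of a perfectoid field, the trace of the valuation ring contains the maximal ideal, cf. [GR] 6.6 and [Sc]. We may thus choose $|\theta|$ arbitrarily close to $1$. ∎

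These two lemmas settle the case $\operatorname{char}k=0$. The next lemma replaces the passage to $\varepsilon=0$ when $\operatorname{char}k=p$. In this case, our assumption on $\rho$ gives $p\in t_iA$ for all $t_i\mid g$.

**1.2.4 Lemma.** *Let $\operatorname{char}k=p$, let $\mathcal B$ be a unit family, and let $t$ be a parameter dividing $g$. There is a monic non-constant $Q\in A_\infty[1/g][z]$ such that $Q(\mathcal B)$ is a unit family with a $0$-center at $t$.*

*Proof.* Choose common $\varepsilon$-centers $\gamma_\varepsilon\in A_\infty[1/g]$ for all $\varepsilon>0$. Then
$$\gamma_{\varepsilon'}-\gamma_\varepsilon\in g^{-\varepsilon}A_\infty\qquad(\varepsilon'\le\varepsilon).\tag{1}$$
Let $V\subset F_\infty$ be the valuation ring at $t$, and let $B$ be the ball there. Let $O$ be the perfect closure of $A/t$, with fraction field $\kappa$. By construction,
$$A_\infty/t=O[t^{1/p^\infty}]/(t),\qquad V/t=\kappa[t^{1/p^\infty}]/(t).$$
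Thus every $f\in t^{-1}V$ has a finite *polar part* $\sum_{0<\eta\le1}f_\eta t^{-\eta}$ with $f_\eta\in\kappa$. If $f^p\in t^{-1}V$, then $(f^p)_\eta=f_{\eta/p}^p$.

*An additive relation.* Let $P\in F_\infty[z]$ be a nonzero polynomial of minimal degree with a zero in $B$. The nonzero $P^{(i)}$ with $i\ge1$ have no zero in $B$, hence none in a slightly larger closed ball $B^+$. Let $b_i$ be their values at a point of $B^+\cap F_\infty$, and scale $P$ so that $\max|b_i|=1$. There is a $\theta<1$ with $|P^{(i)}-b_i|\le\theta|b_i|$ on $B^+$.

Let $\Lambda\in\kappa[T]$ be the reduction of $\sum b_iT^i$. For $z,z'\in B$, the reduction of $P(z)-P(z')$ is $\Lambda(\overline{z-z'})$. Considering three points of $B$, we see that $\Lambda$ is additive.

Now fix a sufficiently small $\varepsilon$. For $\varepsilon'\le\varepsilon$, Taylor's formula shows that the polar part of $P(\gamma_{\varepsilon'})-P(\gamma_\varepsilon)$ is obtained by applying $\Lambda$ to that of $\gamma_{\varepsilon'}-\gam_\varepsilon$. Set
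$$a_\eta=(\gamma_{\varepsilon'}-\gamma_\varepsilon)_\eta\qquad(\varepsilon'<\eta),$$
which does not depend on $\varepsilon'$ by (1). Additive polynomials act on such sequences via $(\mathsf Fa)_\eta=a_{\eta/p}^p$. The pole order of $P(\gamma_{\varepsilon'})$ is at most $\varepsilon'\deg P$, and the polar part of $P(\gamma_\varepsilon)$ is finite. Hence $\Lambda a=0$ on some interval $0<\eta<\eta_0$.

*Regularity of the minimal relation.* We restrict all sequences to this interval. Let $\Lambda_0=\mathsf F^e+\sum_{j<e}\lambda_j\mathsf F^j$ be the monic additive polynomial of least degree that kills $a$. We claim that $\lambda_j\in O$.

Let $\nu$ be the valuation of a height one prime of $A/t$, extended to an algebraic closure of $\kappa$. Fix $\varepsilon_1\le\varepsilon$. For small $\eta$, the element $a_\eta$ is a coefficient of $\gamma_{\varepsilon'}-\gamma_{\varepsilon_1}$, because $\gamma_{\varepsilon_1}-\gamma_\varepsilon$ has a finite polar part. By (1), $\nu(a_\eta)\ge-\varepsilon_1\nu(g/t)$. Thus
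$$\liminf_{\eta\to0}\nu(a_\eta)\ge0.\tag{2}$$

Euclidean division of $\mathsf F^N$ by $\Lambda_0$ leaves a remainder $\sum_{j<e}\lambda_{N,j}\mathsf F^j$, so $\mathsf F^Na=\sum_{j<e}\lambda_{N,j}\mathsf F^ja$. The sequences $a,\dots,\mathsf F^{e-1}a$ are linearly independent, and they remain so on a suitable set of indices $\eta_1,\dots,\eta_e$. By Cramer's rule, the $\lambda_{N,j}$ are linear combinations of the elements $a_{\eta_i/p^N}^{p^N}$, with coefficients independent of $N$. Hence (2) gives $\nu(\lambda_{N,j})\ge-o(p^N)$.

Every root $w$ of $\Lambda_0$ satisfies $w^{p^N}=\sum_{j<e}\lambda_{N,j}w^{p^j}$. Letting $N$ grow, we find $\nu(w)\ge0$. Since $A/t$ is normal, the claim follows.

*Construction of $Q$.* Lift the $\lambda_j\in O\subset A_\infty/t$ to $\tilde\lambda_j\in A_\infty$, and set $\tilde\lambda_e=1$. Choose $\varepsilon_1\le\varepsilon$ with $p^e\varepsilon_1<1$, and put
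$$Q=\sum_{j\le e}\tilde\lambda_j(z-\gamma_{\varepsilon_1})^{p^j}.$$
At each $t_i\mid g$, all $Q^{(m)}$ with $m\ge1$ have norm at most $1$ on $B(\gamma_{\varepsilon_1},|t_i|^{-\varepsilon_1})$, since the intermediate binomial coefficients lie in $t_iA$. As $Q$ is monic, the image ball has radius $1$. At the other prime divisors, $Q$ maps $B(0,1)$ onto itself. Property (MP) passes to the image, so $Q(\mathcal B)$ is a unit family.

For $\eta>p^e\varepsilon'$, the coefficient $Q(\gamma_{\varepsilon'})_\eta$ is independent of $\varepsilon'$. For small $\eta$, it equals $(\Lambda_0a)_\eta=0$. Hence only finitely many of these stable coefficients are nonzero, and they form the polar part of some $\gamma\in F_\infty$. We obtain $|Q-\gamma|_B\le|t|^{-p^e\varepsilon'}$ for all small $\varepsilon'$, so $\gamma$ is a $0$-center. ∎

*Proof of Theorem 1.2.1.* We apply Lemma 1.2.4 successively to the parameters dividing $g$; existing $0$-centers are mapped to $0$-centers. Lemma 1.2.2 then yields a monic non-constant $Q\in F_\infty[z]$ with $|Q|_{\mathcal B(s)}\le1$ at all prime divisors. By (MP), this holds for all $s$. The rescaled balls have radius $1$, so they contain all zeros of $Q$. ∎

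## 2. Nef b-divisors

This chapter is devoted to the following result and its applications.

**2.0.1 Theorem.** *An approximable function with bounded denominators is a model function.*

We argue by induction on $n=\operatorname{trdeg}(K/\operatorname{Frac}R)$. For $n=0$, there is at most one valuation up to scaling, and there is nothing to show. Until the end of Section 2.5, we assume the theorem in transcendence degree $n-1$, and we fix a function $\varphi$ as in its statement.

### 2.1 Reduction to projective space

Choose a model of $K$, on which $u'$ is defined in the arithmetic case, and a finite morphism from its generic fiber to $\mathbb P^n$. We pass to a normal closure and take the norm. By Lemma 1.1.4 and Corollary 1.1.6, we may assume that
$$K=F(z),\qquad F=\operatorname{Frac}R[y_1,\dots,y_{n-1}].$$
In the arithmetic case, $u'$ is then given on the generic fiber by a $\mathbb Q$-divisor on $\mathbb P^n$. We write $\|y\|=\max(1,|y_1|,\dots,|y_{n-1}|)$.

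After scaling $\varphi$ and adding a function $\log|h|$, we may assume the following.

(i) $\varphi(v)\in v(K^\times)$ for all $v$.

(ii) $\varphi=\lim\frac1m\log|f|$, where $f\in R[y,z]$ has total degree at most $Cm$.

We call these $f$ the *approximants*. By (i) and the degree bound, $\varphi(\operatorname{ord}_P)\ne0$ for only finitely many non-constant irreducible $P\in R[y,z]$. Removing these factors from the approximants changes $\varphi$ by a model function. We may therefore add:

(iii) $\varphi(\operatorname{ord}_P)=0$ for all such $P$.

In particular, the approximants can be taken coprime over $F$ to any given polynomial. Let $d\in\mathbb N$ be the value of $\varphi$ at the point at infinity of $\mathbb P^1_F$, so that $d=\lim\frac1m\deg_zf$. In the arithmetic case, after enlarging $C$,
$$\bigl|\varphi(v)-d\log\max(\|y\|_v,|z|_v)\bigr|\le Cv(\pi).\tag{3}$$

### 2.2 The structure of the fibers

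For $s\in\operatorname{Div}(F)$, we view $\varphi$ as a function $\varphi_s$ on the balls over $s$.

**2.2.1 Proposition.** *For each $s$, there are finitely many $P_i\in F[z]$ of degree at most $d$, a constant $c(s)$ and balls $B_j=B(a_j,r_j)$ such that*
$$\varphi_s(B)=\log\max_i|P_i|_B=c(s)+\sum_{j=1}^d\log\max(|z-a_j|_B,r_j).\tag{4}$$

*Proof.* Let $O_s$ be the valuation ring of $s$ in $F$, and normalize $s$ to have value group $\mathbb Z$. Let $\mathcal X$ be obtained from $\mathcal X_0=\mathbb P^1_{O_s}$ by blowing up closed points, and set $D_{\mathcal X}=\sum_E\varphi(\operatorname{ord}_E)E$.

For an approximant $f$, let $H_f\subset\mathcal X$ be the closure of its divisor of zeros on the generic fiber. Then $\frac1m(H_f-\operatorname{div}f)$ tends to $D_{\mathcal X}$. Hence $D_{\mathcal X}$ has non-negative degree on vertical curves. Moreover, for every closed point $x$,
$$e_x:=\operatorname{ord}_xD_{\mathcal X}-\varphi(\operatorname{ord}_x)=\lim\tfrac1m\operatorname{mult}_xH_f$$
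is a non-negative integer. By Izumi's theorem [Re], a divisorial valuation $v$ centered at $x$ is bounded on $\mathcal O_{\mathcal X,x}$ by a multiple of $\operatorname{ord}_x$. Thus $e_x=0$ implies $\varphi(v)=v(D_{\mathcal X})$.

We claim that $\sum e_x^2\deg x$ is bounded along all sequences of blowups.

*Field case.* Take coprime approximants $f,f'$. By Noether's formula,
$$\sum\operatorname{mult}_xH_f\cdot\operatorname{mult}_xH_{f'}\cdot\deg x$$
is at most the value under $s$ of the resultant of their $O_s$-primitive multiples. The resultant of $f$ and $f'$ is a nonzero element of $k[y]$ of degree $O(mm')$. Since $s$ is divisorial, $|s(h)|=O(\deg h)$ for nonzero $h\in k[y]$. The above value is therefore $O(mm')$, which proves the claim.

*Arithmetic case.* Let $Z$ be the pullback of $D_{\mathcal X_0}$ minus $D_{\mathcal X}$. By (3), $Z$ is at most $C'$ times the special fiber, with $C'$ independent of $\mathcal X$. Hence
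$$\sum e_x^2\deg x=-Z^2=Z\cdot D_{\mathcal X}\le C'd.$$

In both cases, we reach a model on which all $e_x$ vanish. For a proper scheme over a local ring with fibers of dimension at most one and $H^1(\mathcal O)=0$, a line bundle of non-negative degree on all vertical curves is globally generated, cf. [Li] 12.1. Generators of $\mathcal O(D_{\mathcal X})$ are the required $P_i$.

The $P_i$ have no common zero on $\mathbb P^1_F$. Thus $\log\max|P_i|$ is subharmonic on the affine Berkovich line, has slope $d$ at infinity, and is locally constant off a finite tree. It has integer slopes and vertices of type 2. Its Laplacian on the affine line is therefore a sum of $d$ Dirac masses at such vertices, which gives the second equality, cf. [BR]. ∎

The $B_j$ are called the *atoms* at $s$. They are unique up to order and hence equivariant. The second equality in (4) persists over any valued extension field. For a ball $B=B(a,r')$, we write $B^r=B(a,\max(r,r'))$.

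### 2.3 Distances between atoms

**2.3.1 Lemma.** *Let $F'/F$ be finite, let $a\in F'$, and let $\log r$ be a model function on $\operatorname{Div}(F')$. Then $s\mapsto\varphi_s(B(a,r(s)))$ is a model function.*

*Proof.* Working locally after a finite extension, we may assume that $r=|h|$ with $h\in F'^\times$. The function is the limit of $\frac1m\log\max_i|f^{(i)}(a)h^i|$, and these functions are bounded by $C\log\max(\|y\|,|a|,|h|)$. By Remark 1.1.2 and (3), it is approximable. The Gauss valuation of $B(a,|h|)$ has value group $s(F'^\times)$, so the denominators are bounded. The induction hypothesis applies. ∎

If $d=0$, this finishes the proof. Let us assume that $d\ge1$. We arrange the $d^2$ *distances* $\max(|a_i-a_j|,r_i,r_j)$ in decreasing order,
$$\delta_1(s)\ge\dots\ge\delta_{d^2}(s).$$
They include the radii. We also set
$$\delta_0=\|y\|\exp\bigl(\varphi(B(0,\|y\|))-c-d\log\|y\|\bigr).$$
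By (4), all atoms lie in $B(0,\delta_0)$, and so $\delta_0\ge\delta_1$.

In the arithmetic case, (3) gives $|c(s)|\le Cs(\pi)$. Evaluating (3) at $B(0,\|y\|)$ and at the atoms, we further obtain
$$-2dCs(\pi)\le\log(\delta_l/\|y\|)\le2Cs(\pi)\qquad(0\le l\le d^2).\tag{5}$$

Let $f\in\bar F[z]$ have degree $M$ and leading coefficient $f_M$. For an approximant $f'$ with denominator $m'$, consider the resultant
$$\mathcal R_{f,f'}(T)=f_M^{\deg_z f'}\prod_{f(\alpha)=0}f'(\alpha+T).$$
Letting $f'$ vary and using (4), we find
$$\begin{aligned}\lim\frac1{m'}\log|\mathcal R_{f,f'}|_{B(0,r)}&=d\log|f_M|+\sum_\alpha\varphi_s(B(\alpha,r))\\&=Mc(s)+\sum_j\log|f|_{B_j^r}.\end{aligned}\tag{6}$$

**2.3.2 Proposition.** *The functions $c$ and $\log\delta_l$ are model functions on $\operatorname{Div}(F)$.*

*Proof.* Let $f$ also run through the approximants in (6). We see that
$$\mathcal E(s,r)=2dc(s)+\sum_{l=1}^{d^2}\log\max(\delta_l(s),r)$$
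is a limit of functions $\frac1N\log|\mathcal R|_{B(0,r)}$, where $\mathcal R=\sum\mathcal R_iT^i\in R[y,T]$ has total degree at most $2C^2N$.

For $0\le\tau\le d^2$, set
$$\mathcal E^*_\tau(s)=\inf_r\bigl(\mathcal E(s,r)-\tau\log r\bigr).$$
Assume first that $\tau$ is rational with $0<\tau<d^2$. The function being minimized is convex in $\log r$ and tends to $+\infty$ at both ends. Hence $\mathcal E^*_\tau$ is the limit of the corresponding infima for the polynomials $\mathcal R$. By the theory of Newton polygons, these are
$$\frac1N\max\bigl\{\lambda\log|\mathcal R_i|+(1-\lambda)\log|\mathcal R_j|\ ;\ 0\le\lambda\le1,\ \lambda i+(1-\lambda)j=\tau N\bigr\}.$$
They are finite maxima of functions $\frac1m\log|h|\le2C^2\log\|y\|$. By Remark 1.1.2, by continuity in $\tau$ and by (5), the functions
$$\mathcal E^*_{d^2-l}=2dc+\log\delta_1+\dots+\log\delta_l\qquad(0\le l\le d^2)$$
are approximable.

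Let us bound their denominators. Fix $s$, and set $P=\sum U_iP_i$ and $P'=\sum U'_iP_i$, where the $U_i,U'_i$ are independent variables carrying the Gauss valuation. The computation (6), applied to $P$ and $P'$, gives
$$\log|\mathcal R_{P,P'}|_{B(0,r)}=\mathcal E(s,r).$$
Thus the $\delta_l(s)$ with $l\geq1$ are the absolute values of the roots of a polynomial of degree $d^2$ over a field with value group $s(F^\times)$. Since $c(s)\in s(F^\times)$, the number $(d^2)!$ is a common denominator.

The induction hypothesis now applies to the $\mathcal E^*_{d^2-l}$, and Lemma 2.3.1 takes care of $\delta_0$. ∎

### 2.4 The maximum principle for atoms

Let $A$ be a regular local ring of a model of a finite extension $F'/F$, and assume that $c$ is determined on $A$. Let $\mathcal C(A)$ be the set of real-valued functions on balls over $\operatorname{Div}(A)$ that are, for some fixed nonzero $h\in A$, limits of functions $\frac1m\log|f|$ with $f\in A[1/h][z]$.

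This set contains $\varphi$. It is stable under sums and, as in Remark 1.1.2, under finite maxima. If $\chi\in\mathcal C(A)$ and $b\in F'^\times$, then $B\mapsto\chi(B^{|b|})$ lies in $\mathcal C(A)$, since $|f|_{B^{|b|}}=\max_i|f^{(i)}b^i|_B$. We set
$$\langle\chi\rangle(s)=\sum_{j=1}^d\chi_s(B_j).$$

**2.4.1 Lemma.** *For $\chi\in\mathcal C(A)$, the function $\langle\chi\rangle$ satisfies the maximum principle.*

*Proof.* Enlarge $h$ so that the $y_i$ lie in $A[1/h]$ and so that $c$ and $\log\delta_0$ vanish at the prime divisors not dividing $h$. Let $f\in A[1/h][z]$ and $b\in A$ be nonzero. By (6) with $r=|b|$ and by Lemma 1.1.5, the function $Mc+\sum_j\log|f|_{B_j^{|b|}}$ lies in $\mathcal M_h$. We may subtract $Mc$, since $c$ is determined on $A$.

On any finite set of valuations, we can choose $b$ so that $|b|$ is smaller than all radii. Hence $\langle\log|f|\rangle\in\mathcal M_h$, and we conclude by Lemma 1.1.5. ∎

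**2.4.2 Proposition.** *Let $a\in F'$, $b\in F'^\times$ and $\chi,\psi\in\mathcal C(A)$. Assume that $\varphi(B(a,|b|))$ and $\langle\chi\rangle$ are determined on $A$. If $\psi\le\chi$ on the atoms contained in $B(a,|b|)$ at every prime divisor of $A$, then the same holds at every $s\in\operatorname{Div}(A)$.*

*Proof.* The function $\lambda=\log\max(|(z-a)/b|,1)$ vanishes on these atoms and is positive on the others. By (4),
$$\langle\lambda\rangle=\varphi(B(a,|b|))-c-d\log|b|$$
is determined on $A$. In particular, atoms not contained in $B(a,|b|)$ occur at only finitely many prime divisors.

For large $N$, we therefore have $\psi\le\chi+N\lambda$ on all atoms at all prime divisors. By Lemma 2.4.1,
$$\langle\max(\psi,\chi+N\lambda)\rangle\le\langle\chi+N\lambda\rangle$$
on $\operatorname{Div}(A)$. The opposite inequality holds term by term. Hence $\psi\le\chi+N\lambda$ on all atoms. ∎

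### 2.5 Locating the atoms

**2.5.1 Proposition.** *For $0\le l\le d^2$, there is a finite set $S_l\subset\bar F$ that meets $B^{\delta_l(s)}$ for every $s$ and every atom $B$ at $s$.*

*Proof.* We may take $S_0=\{0\}$. Let us construct $S_{l+1}\supseteq S_l$. Only valuations with $\delta_{l+1}(s)<\delta_l(s)$ need to be considered.

At such a valuation, call an atom *small* if its radius is at most $\delta_{l+1}$. No distance lies strictly between $\delta_{l+1}$ and $\delta_l$. Thus the other atoms already meet $S_l$, and two atoms at distance less than $\delta_l$ lie in a common ball of radius $\delta_{l+1}$.

*Step 1. There are a finite set $S'\subset\bar F$ and a rational number $0<\theta<1$ such that every small atom lies in $B(a',\delta_l^{1-\theta}\delta_{l+1}^\theta)$ for some $a'\in S'$.*

Fix $a\in S_l$. Choose a regular model $Y$ of a finite extension containing $a$, as in Lemma 1.1.3, for $c$, all $\log\delta_i$ and $\varphi(B(a,\delta_l))$. By quasi-compactness, it suffices to treat the small atoms in $B(a,\delta_l)$ for $s$ centered near a given closed point $\xi$.

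Set $A=\mathcal O_{Y,\xi}$, with maximal ideal $\mathfrak m$. Choose an affine coordinate $z'$ in which $B(a,\delta_l)$ is the unit ball $B_*$, and write $\delta_{l+1}/\delta_l=|\rho|$ with $\rho\in A$.

Let $t$ be a prime factor of $\rho$, so that $A/t$ is regular. The reduction of a small atom in $B_*$ at $t$ is a root of an irreducible polynomial $P_0\in(A/t)[z']$. We claim that $P_0$ has a unit coefficient.

Otherwise the prime $\mathfrak p=(t,P_0)$ of $A[z']$ is contained in $\mathfrak q=\mathfrak mA[z']$. In a regular ring, this implies $\operatorname{ord}_{\mathfrak p}\le\operatorname{ord}_{\mathfrak q}$, cf. [Nag] 38.3. Write each approximant as $f=bf_0$, where the coefficients of $f_0\in A[z']$ have no common factor.

The valuation $\operatorname{ord}_{\mathfrak p}$ extends $\operatorname{ord}_t$. It corresponds to a ball in a residue class of $B_*$ containing an atom, so $\varphi$ is strictly smaller there than at $B_*$. This means that
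$$\lim\tfrac1m\operatorname{ord}_{\mathfrak p}f_0>0.$$
On the other hand, $\operatorname{ord}_{\mathfrak q}$ corresponds to $B_*$ over $\operatorname{ord}_{\mathfrak m}$. At every prime divisor of $A$, the quantity $\frac1m\log|b|$ tends to $\varphi(B_*)$, and the poles of the elements $b$ lie on a fixed divisor. Since $\varphi(B_*)$ is determined on $A$, we obtain
$$\liminf\tfrac1m\operatorname{ord}_{\mathfrak m}b\ge\lim\tfrac1m\operatorname{ord}_{\mathfrak q}f.$$
Hence $\frac1m\operatorname{ord}_{\mathfrak q}f_0$ tends to zero. This contradiction proves the claim.

Let $P\in A[z']$ be the product of lifts of all these $P_0$, for all $t\mid\rho$. Choose a neighborhood $U$ of $\xi$ on which our descriptions of $B_*$ and $\rho$ remain valid, $P$ has regular coefficients generating the unit ideal, and all components of $\operatorname{div}\rho$ contain $\xi$. Set
$$\chi(B)=\varphi(B^{\delta_{l+1}})-\varphi(B_*).$$
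Then
$$\langle\chi\rangle=dc+\sum_{i\geq1}\log\max(\delta_i,\delta_{l+1})-d\varphi(B_*)$$
is determined on the local rings of $U$.

At the prime divisors of $U$, we have $|P|<1$ on the small atoms in $B_*$, while $\chi=0$ and $|P|\le1$ on the other atoms in $B_*$. For large $N$, the hypothesis of Proposition 2.4.2 thus holds with $\psi=N\log|P|$. For every $s$ centered in $U$ and every small atom $B\subseteq B_*$, it follows that
$$N\log|P|_B\le\chi(B)\le\log|\rho|_s.$$
Since $|P|_{B_*}=1$, some root $\beta$ of $P$ satisfies $|z'-\beta|_B\le|\rho|_s^{1/(N\deg P)}$. This completes Step 1.

*Step 2. Exact centers.*

Fix $a'\in S'$. Set $r=\delta_l^{1-\theta}\delta_{l+1}^\theta$ and $r'=(r\delta_l)^{1/2}$. For $1\le j\le d$, consider the two model functions
$$\varphi(B(a',\delta_l))-\varphi(B(a',r''))-j\log(\delta_l/r''),\qquad r''\in\{r,r'\}.\tag{7}$$
Let $\delta_{l+1}(s)<\delta_l(s)$. By convexity, both functions vanish at $s$ if and only if $\varphi_s(B(a',\cdot))$ has constant slope $j$ between $\log r$ and $\log\delta_l$. By (4) and the gap between the distances, this holds if and only if $B(a',r)$ contains exactly $j$ atoms.

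Choose a new regular model $Y$, of a finite extension containing $a'$, as in Lemma 1.1.3 for $c$, $\log r$, $\log\delta_{l+1}$, $\varphi(B(a',r))$ and the functions (7). Each of these has locally constant sign, so it vanishes at $s$ exactly when the center of $s$ avoids its support. We obtain an open set $\Omega\subseteq Y$ with the following property: if $\delta_{l+1}(s)<\delta_l(s)$, then $B(a',r)$ contains an atom exactly when $s$ is centered in $\Omega$.

Let $Z$ be the support of $\log(\delta_{l+1}/r)$. In the arithmetic case, $Z$ lies in the special fiber by (5). Hence $\Omega\cap Z$ is of finite type over $k$, and it suffices to work near one of its closed points $\xi$.

Set $A=\mathcal O_{Y,\xi}$. Choose a coordinate $z'$ in which $B(a',r)$ is the unit ball, and write $\delta_{l+1}/r=|\rho|$ with a monomial $\rho$. If $|\rho|_s<1$, let $\mathcal B(s)$ be the unique ball of radius $|\rho|_s$ that contains the atoms in the unit ball. Otherwise, let $\mathcal B(s)$ be the unit ball.

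Let us verify (MP), for $A'$ and $Q$ as in its statement. At valuations with $|\rho|_s<1$, it follows from Proposition 2.4.2 over $A'$, with $\chi=0$ and $\psi(B)=\log|Q|_{B^{\delta_{l+1}}}$. At the other valuations, it holds because the coefficients of $Q$ lie in $A'[1/\rho]$.

Theorem 1.2.1 yields an element $\alpha$ lying in all $\mathcal B(s)$. By equivariance, its conjugates do so as well. Its minimal polynomial $Q\in A[z']$ therefore satisfies
$$|Q|_{\mathcal B(s)}\le|\rho|_s^{\deg Q}.$$
This inequality holds at all prime divisors of a small neighborhood $U\subseteq\Omega$ of $\xi$. By the argument just given for (MP), it holds for all $s$ centered in $U$. Hence $\alpha\in\mathcal B(s)$ for these $s$. Finitely many such $U$ cover $\Omega\cap Z$, and we add the corresponding points to $S_{l+1}$. ∎

*Proof of Theorem 2.0.1.* Since $\delta_{d^2}$ is at most every radius, the finite set $S=S_{d^2}$ meets every atom. We may thus take $a_j\in S$ in (4). For every ball $B$,
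$$\varphi_s(B)=\min_{a\in S}\varphi_s\bigl(B(a,|z-a|_B)\bigr).$$
Indeed, $\varphi_s$ is increasing, and (4) gives equality when $|z-a|_B$ is minimal.

For $a\in S$, the function $\varphi_s(B(a,r))$ is convex in $\log r$, with integer slopes increasing from $0$ to $d$. Its breaks lie among the radii $\max(\delta_l,|a-a'|)$ with $a'\in S$. Let $c_{a,j}$ be the minimum of $\varphi(B(a,r))-j\log r$ over this finite list of radii. It is a model function on $\operatorname{Div}(F(S))$, by Lemma 2.3.1 and Proposition 2.3.2. We obtain
$$\varphi=\min_{a\in S}\ \max_{0\le j\le d}\bigl(c_{a,j}+j\log|z-a|\bigr).$$
By (iii) and the definition of $d$, this also holds at the valuations that are trivial on $F(S)$. Thus $\varphi$ becomes a model function on $F(S)(z)$, and we conclude by Lemma 1.1.4. ∎

### 2.6 Zariski decompositions and semipositive metrics

**2.6.1 Theorem.** *A nef b-divisor $W$ on a normal projective variety $X$ over a perfect field is $\mathbb Q$-Cartier if and only if its coefficients have bounded denominators.*

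*Proof.* Necessity is clear. By Theorem 2.0.1, it suffices to show that the coefficient function of $W$ is approximable.

Fix a Cartier divisor $L\ge W_X$ and an effective ample divisor $H$ on $X$. Given a finite set $\Sigma$ of prime divisors over $X$, choose a normalized blowup $\mu\colon Y\to X$ carrying them. There is an ample $\mathbb Q$-divisor $H'\le\mu^*H$ with arbitrarily small coefficients along $\Sigma$.

For each $E\in\Sigma$, movability provides $f$ and $m$ such that $\operatorname{div}f+m(W_Y+H')\ge0$, with equality along $E$. Pushing forward to $X$, we see that $\frac1m\log|f|\le\varphi_{L+H}$. The maximum of these functions approximates $W$ on $\Sigma$, and Remark 1.1.2 applies. ∎

For a big Cartier divisor $D$ on $X$ and a prime divisor $E$ over $X$, let $\sigma_E(D)$ be the infimum of $\operatorname{ord}_ED'$ over all effective $D'\sim_{\mathbb Q}D$.

**2.6.2 Corollary.** *The following are equivalent:*

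(i) *The $\sigma_E(D)$ are rational with bounded denominators.*

(ii) *On some model $\mu\colon Y\to X$, we have $\mu^*D=P+N$ with $\mathbb Q$-Cartier $\mathbb Q$-divisors, where $P$ is nef, $N$ is effective, and $H^0(Y,mP)=H^0(X,mD)$ for all sufficiently divisible $m$.*

*Proof.* Assume (ii). The asymptotic vanishing orders of the nef and big divisor $P$ are zero, so $\sigma_E(D)=\operatorname{ord}_EN$.

Assume (i). The function $\varphi_D-\sigma(D)$ is the supremum of the functions $\frac1m\log|f|$ with $f\in H^0(X,mD)$, so it is approximable. By Theorem 2.0.1, it equals some $\varphi_P$. It remains to see that $P$ is nef.

Otherwise $P\cdot C<0$ for a curve $C$ on a regular alteration, where we may assume $C$ regular after blowing up points. Embed the conormal bundle of $C$ into a sum of copies of a line bundle of degree $e>0$. A nonzero section of $mP$ vanishing to order $i$ along $C$ then gives $ie+m\,P\cdot C\ge0$. But by the construction of $P$, the ratio $i/m$ can be made arbitrarily small. ∎

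Finally, let $R$ be a complete discrete valuation ring as above. Let $X$ be a smooth projective variety over $\operatorname{Frac}R$, and let $L$ be a line bundle on $X$. We fix a projective model $(\mathcal X,\mathcal L)$ and describe metrics by their potentials $\varphi=\log(\|\cdot\|_{\mathcal L}/\|\cdot\|)$. The divisorial points of $X^{\mathrm{an}}$ are the divisorial valuations with $v(\pi)=1$.

We call a metric *semipositive* if, on these points, it is a limit of metrics given by nef $\mathbb Q$-models of $L$ whose potentials are uniformly bounded above. This includes uniform limits and decreasing limits. The metric has *bounded denominators* if there is an $N\geq1$ with $N\varphi(v)\in v(K^\times)$ at all divisorial points, where $K$ is the function field of $X$.

**2.6.3 Theorem.** *A bounded semipositive metric on $L$ agrees with a model metric at all divisorial points if and only if it has bounded denominators.*

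*Proof.* Necessity is clear. For the converse, extend $\varphi$ by homogeneity, and by zero where $v(\pi)=0$. Choose divisors representing $\mathcal L$ and an ample line bundle $\mathcal H$ on $\mathcal X$.

We may assume that each approximating nef model lives on a blowup of $\mathcal X$ in its special fiber. Its sum with $\mathcal H$ becomes ample after an arbitrarily small vertical perturbation. Using sections and Remark 1.1.2, we see that $\varphi+\varphi_{\mathcal L+\mathcal H}$ is approximable. By Theorem 2.0.1,
$$N\varphi=\log\max_i|f_i|-\log\max_j|g_j|\tag{8}$$
for some $N\geq1$ and some $f_i,g_j\in K^\times$.

It remains to show that no modification of $X$ is needed. Cover $X^{\mathrm{an}}$ by finitely many strictly affinoid domains $U$ on which there are algebraic étale coordinates and the model metrics of $\mathcal L$ and $\mathcal H$ are trivial. Clearing denominators, we may assume that the $f_i$ and $g_j$ are regular on $U$.

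There is an $r_0>0$ such that the coordinate polydisc of radius $r_0$ around any point of $U$, taken over its completed residue field, maps into $U$. For a divisorial point $x\in U$ and $r\le r_0$ in $|\pi|^{\mathbb Q}$, let $x_r$ be the image of the Gauss point of radius $r$. It is again divisorial.

The function $\varphi(x_r)$ is convex and increasing in $\log r$, being a limit of normalized logarithms of Gauss norms. By (8), its slopes lie in $\frac1N\mathbb Z$, and it tends to $\varphi(x)$ as $r\to0$. If $|\varphi|\le C$, it must therefore be constant for $\log r<\log r_0-2CN$.

Fix such an $r\in|\pi|^{\mathbb Z}$. Then
$$N\varphi(x)=\log\max_{i,\alpha}|f_i^{(\alpha)}(x)|r^{|\alpha|}-\log\max_{j,\alpha}|g_j^{(\alpha)}(x)|r^{|\alpha|}.$$
In each maximum, the functions have no common zero on $U$ and the terms tend to zero uniformly, so finitely many terms suffice. Thus $\varphi$ agrees on divisorial points with a piecewise $\mathbb Q$-linear function on $X^{\mathrm{an}}$. Such functions define model metrics, cf. [GM]. ∎

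Boundedness cannot be omitted: the decreasing limit of the functions $\log\max(|z|,|\pi|^j)$ defines a metric on $\mathcal O_{\mathbb P^1}(1)$ that has bounded denominators and is not a model metric.
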